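\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{mcor}[main]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{examples}[theorem]{Examples}
\newtheorem{question}[theorem]{Question}
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}

\def\G{\Gamma}
\def\ca{\curvearrowright}
\def\E{\mathbb E}
\def\PP{\mathbb P}
\def\N{\mathcal N_M(A)}
\def\QC{\mathsf{QC}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ad}{Ad}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Quasi-cocycles and Cartan subalgebras]{Quasi-cocycles on groups and Cartan subalgebras in factors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{46L36; 20F65}
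\keywords{quasi-cocycles, Cartan subalgebras, weak compactness}

\begin{abstract}
Let $\G$ be a non-amenable countable group with an unbounded quasi-cocycle into a multiple of $\ell^p(\G)$, for some $1<p<\infty$. We prove that if $\G$ is i.c.c., then $L\G$ has no diffuse regular abelian subalgebra, and in particular no Cartan subalgebra. We also prove that the crossed product by any free, ergodic, compact action of $\G$ has a unique Cartan subalgebra up to unitary conjugacy. No approximation property is assumed, and $\G$ need not act on a hyperbolic space or have an unbounded cocycle.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

A ${\rm II}_1$ factor comes from a measured equivalence relation, possibly twisted by a $2$-cocycle, exactly when it has a \emph{Cartan subalgebra}: a maximal abelian subalgebra whose normalizer generates the factor. Voiculescu \cite{Vo} proved that the free group factors have none. It is expected that the same holds for group factors under much weaker cohomological or negative curvature assumptions; see \cite{IoICM}.

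The main approach to this problem is due to Ozawa and Popa \cite{OPI,OPII} and was developed in \cite{CS,PVI,PVII}. It has two steps. Weak amenability of the group shows that a Cartan subalgebra is \emph{weakly compact}, and negative curvature then excludes the weakly compact ones. The second step is available for all the properly proximal groups of Boutonnet, Ioana, and Peterson \cite{BIP}. These include the groups with positive first $\ell^2$-Betti number, by Ding \cite{Ding}, and the acylindrically hyperbolic groups, by Osin, Toyosawa, and Yang \cite{OTY}. The first step is the obstacle, since such groups need not be weakly amenable or even exact. It has been bypassed when there is additional algebraic structure, such as a splitting or a suitable quotient \cite{IoAFP,DI,CIK}. Here we obtain the first step from a quasi-cocycle alone.

\subsection*{Statement of results}
Chifan, Sinclair, and Udrea \cite{CSU} showed that an unbounded quasi-cocycle into a mixing, non-amenable representation rules out central sequences in an i.c.c.\ group factor. They asked whether an unbounded quasi-cocycle into $\ell^2(\G)^{\oplus\infty}$ also rules out tensor decompositions when $\G$ is exact, and Chifan \cite{ChPrime} has recently proved that it does. We treat Cartan decompositions. We do not assume exactness, and we allow any finite exponent $p>1$.

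\begin{notation}
A countable group $\G$ satisfies \emph{condition} $\QC$ if it is non-amenable and, for some $1<p<\infty$, admits an unbounded quasi-cocycle into $\ell^p(\G\times\mathbb N)$, where $\G$ acts by left translation on the first coordinate.
\end{notation}

\noindent A von Neumann subalgebra $A\subset M$ is \emph{regular} if its unitary normalizer $\N$ generates $M$.

\begin{main}\label{A}
If $\G$ is i.c.c.\ and satisfies condition $\QC$, then $L\G$ has no diffuse regular abelian subalgebra. In particular, $L\G$ has no Cartan subalgebra.
\end{main}

A probability measure preserving (p.m.p.) action is \emph{compact} if its Koopman representation is a direct sum of finite-dimensional representations. Profinite actions and translation actions on compact groups are examples.

\begin{main}\label{B}
If $\G$ satisfies condition $\QC$ and $\G\ca X$ is a free, ergodic, compact p.m.p.\ action, then every Cartan subalgebra of $L^\infty(X)\rtimes\G$ is unitarily conjugate to $L^\infty(X)$.
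\end{main}

\begin{mcor}\label{C}
Theorems \ref{A} and \ref{B} apply to all non-amenable groups in Thom's class $\mathcal D_{reg}$, and to all non-amenable groups with $H^1(\G,\ell^p(\G))\neq0$ for some $1<p<\infty$.
\end{mcor}

The first class contains the acylindrically hyperbolic groups and the groups with positive first $\ell^2$-Betti number. We know of no published proof of Theorem \ref{A} even for these two subclasses. The second class is closed under quasi-isometry of finitely generated groups, so it gives an obstruction to Cartan subalgebras that can be read off the Cayley graph.

The result that replaces weak amenability is the following. It includes group factors, by taking $X$ to be a point.

\begin{main}\label{D}
Let $\G$ satisfy condition $\QC$, and let $\G\ca X$ be an ergodic, compact p.m.p.\ action such that $M=L^\infty(X)\rtimes\G$ is a factor. Then every regular abelian subalgebra $A\subset M$ is weakly compact.
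\end{main}

The proof compares exponential rates. If $A$ is not weakly compact, then refining a partition of $A$ along $n$ steps of a random walk in $\N$ produces exponentially small projections. We cannot approximate these well by short words in $\G$. However, Jensen's inequality shows that they retain a correlation $e^{-\varepsilon n}$ with linear combinations of words of length $O(n)$. We place two such combinations on either side of a long random element of $\G$. The quasi-cocycle forces them to behave like free elements, up to an error $e^{-cn}$ with $c>\varepsilon$. This is incompatible with the commutativity and regularity of $A$.

\subsection*{Outline of the paper}
Section 1 fixes conventions, lists examples, and introduces the transfer operators that measure the correlation. Section 2 proves two estimates for quasi-cocycles along random walks, and a quantitative form of the failure of weak compactness. Section 3 proves the theorems and explains what the method leaves open.

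\section{Background and Methods}

\subsection{Quasi-cocycles}
Let $V=\ell^p(\G\times\mathbb N)$ with $1<p<\infty$. We use real scalars, which loses no generality. For $\xi\in V$ and $x\in\G$ put $|\xi|(x)=\|\xi(x,\cdot)\|_p$. For $G\subset\G$, let $1_G\xi$ be the restriction of $\xi$ to $G\times\mathbb N$.

A map $q:\G\to V$ is a \emph{quasi-cocycle} if $q(gh)-q(g)-gq(h)$ is uniformly bounded. Replacing $q(g)$ by $\frac12(q(g)-gq(g^{-1}))$ changes it by a bounded amount \cite{Tho}. After this replacement and a rescaling we may, and always will, assume
\begin{equation}\label{qc}
\|q(gh)-q(g)-gq(h)\|\le1,\qquad q(g^{-1})=-g^{-1}q(g).
\end{equation}
In particular $\|q(g)\|=O(m)$ when $g$ is a product of $m$ elements of a fixed finite set.

Let $g$ be a random element of $\G$, and let $\rho$ be the norm of convolution by its law on $\ell^p(\G)$. H\"older's inequality gives
\begin{equation}\label{gap}
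\E|\varphi(g\xi)|\le\rho\,\|\varphi\|\,\|\xi\|,\qquad \PP(g=x)\le\rho
\end{equation}
for $\varphi\in V^*$, $\xi\in V$, and $x\in\G$. If $\G$ is non-amenable, there is a symmetric, finitely supported law with $\rho\le1/2$. This follows from Kesten's theorem and interpolation, after passing to a convolution power.

\subsection{Groups satisfying condition $\QC$}
The following list gives Corollary \ref{C}.

\begin{examples}\leavevmode
\begin{enumerate}
\renewcommand{\labelenumi}{{\bf\alph{enumi}.}}
\item A non-amenable group in $\mathcal D_{reg}$ has an unbounded quasi-cocycle into $\ell^2(\G)$ \cite{Tho,CSU}. This covers acylindrically hyperbolic groups \cite{HO,Osin} and groups with positive first $\ell^2$-Betti number \cite{PeTho}.
\item A bounded cocycle into a uniformly convex space is a coboundary. Hence a non-amenable group with $H^1(\G,\ell^p(\G))\ne0$ satisfies $\QC$. For finitely generated non-amenable groups this non-vanishing means that there is a non-constant $p$-harmonic function of finite energy, which is a quasi-isometry invariant condition \cite{HS}.
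\end{enumerate}
\end{examples}

\subsection{Compact actions and weak compactness}\label{compact}
Throughout, $\G\ca X$ is ergodic and compact, $B=L^\infty(X)$, and $M=B\rtimes\G$, with trace $\tau$. For $x=\sum_g x_gu_g\in L^2(M)$ and $H\subset\G$, put $P_Hx=\sum_{g\in H}x_gu_g$ and $\supp x=\{g:x_g\ne0\}$.

Let $\mathcal V\subset L^2(X)$ be a finite-dimensional invariant subspace with orthonormal basis $(e_i)$. By ergodicity $\sum_i|e_i|^2=\dim\mathcal V$, so
\[
\|b\|_\infty\le(\dim\mathcal V)^{1/2}\|b\|_2\qquad(b\in\mathcal V).
\]
The union $B_0$ of these subspaces is therefore a weakly dense $*$-subalgebra of $B$. The algebraic crossed product $M_0$ of $B_0$ by $\G$ is weakly dense in $M$. If $1\in\mathcal V$, then the span $\mathcal V^m$ of the $m$-fold products is invariant, and by commutativity it has dimension at most $(m+1)^{\dim\mathcal V}$. Thus
\begin{equation}\label{coeff}
\|b\|_\infty\le(m+1)^{\dim\mathcal V/2}\,\|b\|_2\qquad(b\in\mathcal V^m).
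\end{equation}

Let $A\subset M$ be regular and abelian. For $v\in\N$, let $\sigma_v$ be the unitary on $L^2(A)$ induced by $\Ad v$. Following \cite{OPI}, $A$ is \emph{weakly compact} if there is a state on $\mathbb B(L^2(A))$ that restricts to $\tau$ on $A$ and is invariant under conjugation by $\mathcal U(A)$ and by all the $\sigma_v$.

We write $A\prec_MB$ for Popa's intertwining relation, and use two facts about it. First, $A\prec_MB$ if there is an $A$-central state on $\langle M,e_B\rangle$ that is normal on $M$ and does not vanish on $Me_BM$; see \cite[Lemma 3.3]{OPII} and \cite[Lemma 2.4]{BIP}. Second, two Cartan subalgebras of a ${\rm II}_1$ factor with $A\prec_MB$ are unitarily conjugate \cite[Theorem A.1]{Po}.

\subsection{Transfer operators}\label{transfer}
A \emph{system} is a random finite family $(K_i,L_i)_i$ in $M\times M_0$, with finitely many possible values, such that each of
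\[
\sum_iK_i^*K_i,\qquad\sum_iK_iK_i^*,\qquad\sum_iL_i^*L_i,\qquad\sum_iL_iL_i^*
\]
is at most $1$. In our application $K_i$ is built from $A$ and $\N$, and $L_i$ is a finitely supported substitute for it. The \emph{transfer operator} of the system is
\[
T:L^2(M)\to L^2(M),\qquad Tx=\E\sum_iL_i^*xK_i.
\]
Since $\ip{Tx}{y}=\E\sum_i\ip{xK_i}{L_iy}$, it is a contraction. Its adjoint is the transfer operator of $(K_i^*,L_i^*)_i$. If $T'$ comes from an independent system $(K'_j,L'_j)_j$, then $T'T$ comes from the system $(K_iK'_j,L_iL'_j)_{i,j}$.

\section{Technical Results}

From now on $\G$ is non-amenable and $q:\G\to V$ is unbounded and satisfies \eqref{qc}. We first show that, for a long random word $w$, the vector $q(w)$ has large mass on a small set whose position is hard to predict from either end of $w$.

\begin{prop}\label{marker}
There are a symmetric, finitely supported probability measure $\mu$ on $\G$ and a constant $C$ with the following property. For each $k\ge1$ one can define, on a finite probability space, independent elements $b_1,\dots,b_{3k}$ of law $\mu$ and a set $G\subset\G$ such that, with $w=b_1\cdots b_{3k}$:
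\begin{enumerate}
\item $|G|\le Ck$;
\item $\PP(x\in G)\le Ck2^{-k}$ and $\PP(x\in w^{-1}G)\le Ck2^{-k}$ for all $x\in\G$;
\item $\|1_Gq(w)\|^p\ge k/C$ with probability at least $1-2^{-k}$.
\end{enumerate}
\end{prop}

\begin{proof}
Fix a symmetric, finitely supported law $\nu$ with $\rho\le1/2$. For any $s_1,\dots,s_m\in\G$ we have the telescoping identity
\begin{equation}\label{tele}
\begin{gathered}
q(s_1\cdots s_m)=\sum_{j=1}^m s_1\cdots s_{j-1}Z_j,\\
Z_j=q(s_j\cdots s_m)-s_jq(s_{j+1}\cdots s_m).
\end{gathered}
\end{equation}
Here $\|Z_j\|\le\|q(s_j)\|+1$, and $Z_j$ does not involve $s_1,\dots,s_{j-1}$. If the $s_j$ are independent of law $\nu$, then \eqref{gap} gives
\begin{equation}\label{mean}
\E|\varphi(q(s_1\cdots s_m))|\le C_0\|\varphi\|\qquad(\varphi\in V^*),
\end{equation}
with $C_0$ independent of $m$ and $\varphi$.

Put $\kappa=108^{-4}$ and $K=2+C_0/\kappa$. Choose $g_0$ with $\|q(g_0)\|>2K+3$. There are a finite set $E\subset\G$ and, for $g=g_0^{\pm1}$, functionals $\varphi_g$ of norm at most one, supported on $E\times\mathbb N$, with $\varphi_g(q(g))\ge2K+3$.

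Let $l$ be a large integer, fixed below. Define blocks $b_t=a_tg_tc_t$ for $1\le t\le3k$, where $a_t,c_t$ have law $\nu^{*l}$, the letter $g_t$ is uniform in $\{g_0,g_0^{-1}\}$, and all are independent. Let $\mu$ be the law of $b_t$. Set
\[
\gamma_t=b_1\cdots b_{t-1}a_t,\qquad\delta_t=c_tb_{t+1}\cdots b_{3k},\qquad G=\bigcup_{k<t\le2k}\gamma_tE,
\]
so that $w=\gamma_tg_t\delta_t$. For $k<t\le2k$, each of $\gamma_t$ and $\delta_t$ contains at least $k$ complete blocks. So (1) and (2) hold for any $C\ge|E|$, by \eqref{gap}.

Call $t\in(k,2k]$ \emph{left-bad} if $|\varphi_{g_t}(q(\gamma_t^{-1}))|>K$. Call it \emph{right-bad} if $|\varphi_{g_t}(g_tq(\delta_t))|>K$, or if $\gamma_j=\gamma_t$ for some $j>t$.

\medskip
\noindent{\bf Claim.} If $l$ is large enough, independently of $k$, then the probability that there are at least $k/4$ right-bad indices is at most $4^{-k}$. The same holds for left-bad indices.

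\medskip
Put $\psi_t(\xi)=\varphi_{g_t}(g_t\xi)$, and let $Z_j$ be as in \eqref{tele} for the word $b_1\cdots b_{3k}$. Then $\|Z_j\|\le C_l$, where $C_l=O(l)$, and $q(\delta_t)$ is within distance $1$ of
\[
q(c_t)+\sum_{j>t}c_tb_{t+1}\cdots b_{j-1}Z_j.
\]
Let $\mathcal E_{t,t}$ be the event $|\psi_t(q(c_t))|>K-2$. For $j>t$, let $\mathcal E_{t,j}$ be the event that
\[
|\psi_t(c_tb_{t+1}\cdots b_{j-1}Z_j)|>2^{-(j-t)}\quad\text{or}\quad\gamma_j=\gamma_t.
\]
If $t$ is right-bad, then $\mathcal E_{t,j}$ occurs for some $j\ge t$. This event depends only on the letters in blocks of index at least $t$.

Conditionally on the letters in blocks of index greater than $j$, the event $\mathcal E_{t,j}$ has probability at most $\kappa^{j-t+1}$. For $j=t$ this follows from \eqref{mean} and Markov's inequality. For $j>t$, condition also on $g_t$ and on the letters of block $j$. Then \eqref{gap} bounds the probability by $(C_l2^{j-t}+1)2^{-l(j-t)}$, so it suffices to choose $l$ with $(2C_l+1)2^{-l}\le\kappa^2$.

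Suppose that there are at least $k/4$ right-bad indices. Take the first one, $t$, and an interval $[t,j]$ for which $\mathcal E_{t,j}$ occurs. Repeat with the first right-bad index after $j$, and so on. This produces disjoint intervals of total length at least $k/4$. There are at most $3^{3k}$ families of disjoint intervals in $[1,3k]$. For a fixed family of total length at least $k/4$, successive conditioning shows that all its events occur with probability at most $\kappa^{k/4}$. Since $27^k\kappa^{k/4}=4^{-k}$, the assertion on right-bad indices follows. For left-bad indices, apply the same argument to $b_{3k}^{-1}\cdots b_1^{-1}$. $\blacksquare$

\medskip
Thus, with probability at least $1-2^{-k}$, at least $k/2$ indices $t\in(k,2k]$ are neither left-bad nor right-bad. The corresponding $\gamma_t$ are distinct. By \eqref{qc}, the vector $\gamma_t^{-1}q(w)$ is within distance $2$ of
\[
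-q(\gamma_t^{-1})+q(g_t)+g_tq(\delta_t).
\]
For these indices we therefore have $\varphi_{g_t}(\gamma_t^{-1}q(w))\ge1$, and so $\|1_{\gamma_tE}\,q(w)\|\ge1$. Each point of $\G$ belongs to at most $|E|$ of the corresponding sets $\gamma_tE$. This proves (3) with $C=2|E|$.
\end{proof}

We keep this $\mu$ for the rest of the paper. The next result says that the random element $w$ makes short elements of $M_0$ behave as if they were free. The proof uses a ping-pong decomposition in the manner of Powers. Counting estimates for products of quasi-cocycle balls, in a related spirit, appear in \cite[Section 2]{CSU} and \cite[Section 2]{ChPrime}.

Fix a finite set $\mathcal F\subset M_0$. An \emph{$\mathcal F$-family of length $m$} is a family of products
\[
a_i=a^{(1)}_{i_1}\cdots a^{(m)}_{i_m},\qquad i=(i_1,\dots,i_m),
\]
where, for each $r$, $(a^{(r)}_s)_s$ is a finite family in $\mathcal F$ with $\sum_sa^{(r)}_sa^{(r)*}_s\le1$. We write $\alpha\lesssim\beta$ if $\alpha\le C'n^{C'}\beta$, where $C'$ depends only on $\mathcal F$ and the data already fixed. It is essential that the exponential rates below do not depend on $\mathcal F$.

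\begin{prop}\label{free}
There is an integer $J$, depending on $\mathcal F$, such that the following holds for all large multiples $n$ of $J$. Let $(a_i)$ and $(a'_j)$ be $\mathcal F$-families of length $4n$, and let $w$ be as in Proposition \ref{marker} with $k=2n$. Then there are random elements $f_i,f'_j\in M_0$, defined on the same probability space as $w$, such that:
\begin{enumerate}
\item $\sum_i\|f_i\|_2^2\le1$ and $\E\sum_i\|a_i-f_i\|_2^2\lesssim2^{-n}$, and likewise for $(f'_j)$ and $(a'_j)$;
\item outside an event of probability at most $4^{-n}$, for all $i,j$,
\[
\|f_i^*u_wf'_j\|_4^4\lesssim2^n\bigl(\|f_i\|_2^2+\|f'_j\|_2^2\bigr)\|f_i\|_2^2\,\|f'_j\|_2^2.
\]
\end{enumerate}
\end{prop}

\begin{proof}
Let $\Sigma\subset\G$ be a finite set containing the supports of the elements of $\mathcal F$. Choose $J$ with $|\Sigma|^{4/J}\le2$, and put $\Sigma_n=\Sigma^{4n/J}$. Then $|\Sigma_n|\le2^n$. Grouping the factors into $J$ segments of equal length, write
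\[
a_i=d^{(1)}_{i_1}\cdots d^{(J)}_{i_J},\qquad\supp d^{(r)}_s\subset\Sigma_n,\qquad\sum_sd^{(r)}_sd^{(r)*}_s\le1.
\]

Let $G$ be the set from Proposition \ref{marker}. Choose $\theta\in V^*$ of norm at most one, supported on $G\times\mathbb N$, with $\theta(q(w))=\|1_Gq(w)\|$. Put $\theta'(\xi)=-\theta(w\xi)$, which is supported on $w^{-1}G\times\mathbb N$. We have $|\theta(h\xi)|^p\le\sum_{x\in G}|\xi|(h^{-1}x)^p$. Hence, for fixed $\xi\in V$,
\begin{equation}\label{count}
\sum_{h\in\G}|\theta(h\xi)|^p\lesssim\|\xi\|^p,\qquad
\sup_{h\in\G}\E|\theta(h\xi)|^p\lesssim4^{-n}\|\xi\|^p.
\end{equation}
The same estimates hold for $\theta'$.

\medskip
\noindent{\bf Step 1.} {\it Construction of the $f_i$.}
Let
\[
H=\{h\in\G:\ |\theta(hq(g))|>1\text{ for some }g\in\Sigma_n\}.
\]
Since $\|q(g)\|=O(n)$ on $\Sigma_n$, \eqref{count} gives $|H|\lesssim2^n$ and $\sup_h\PP(h\in H)\lesssim2^{-n}$. We multiply the segments one at a time, deleting the Fourier coefficients on $H$ before each multiplication:
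\[
\xi_\emptyset=1,\qquad\xi_{i_1\dots i_r}=\bigl((1-P_H)\xi_{i_1\dots i_{r-1}}\bigr)\,d^{(r)}_{i_r},\qquad f_i=\xi_{i_1\dots i_J}.
\]
All Fourier coefficients here lie in $\mathcal V^{4n}$, for a fixed $\mathcal V$ as in Section \ref{compact}, so \eqref{coeff} applies to them.

Give finite families in $L^2(M)$ the Hilbert direct sum norm. The maps $D_r:(\zeta_\alpha)_\alpha\mapsto(\zeta_\alpha d^{(r)}_s)_{\alpha,s}$ are contractions, and so are the maps $\tilde D_r=D_r(1-P_H)$. Therefore $\sum_i\|f_i\|_2^2\le1$. Telescoping in the two possible orders gives
\begin{align}
(a_i-f_i)_i&=\sum_{r=1}^J\tilde D_J\cdots\tilde D_{r+1}\,D_rP_H\,D_{r-1}\cdots D_1(1)\label{last}\\
&=\sum_{r=1}^JD_J\cdots D_{r+1}\,D_rP_H\,\tilde D_{r-1}\cdots\tilde D_1(1).\label{first}
\end{align}
In \eqref{last}, the family $D_{r-1}\cdots D_1(1)$ is not random and has norm at most one. So $\E\sum_i\|a_i-f_i\|_2^2\le J^2\sup_h\PP(h\in H)$, which proves (1).

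In \eqref{first}, each component of each summand is $P_H\xi$ times a contraction, where $\xi=\xi_{i_1\dots i_{r-1}}$ has $\|\xi\|_2\le1$. By \eqref{coeff}, $\|P_H\xi\|_\infty\le\sum_{h\in H}\|\xi_h\|_\infty\lesssim|H|^{1/2}$. Hence
\begin{equation}\label{opnorm}
\|f_i\|_\infty\lesssim2^{n/2}.
\end{equation}

Finally, every $y\in\supp f_i$ can be written as $g_1\cdots g_J$ with $g_r\in\Sigma_n$ and $g_1\cdots g_{r-1}\notin H$ for all $r$. By \eqref{qc},
\begin{equation}\label{small}
|\theta(q(y))|\le2J\qquad(y\in\supp f_i).
\end{equation}
Construct the $f'_j$ in the same way from $(a'_j)$ and $\theta'$.

\medskip
\noindent{\bf Step 2.} {\it The fourth moment.}
For large $n$, Proposition \ref{marker}(3) gives $\theta(q(w))\ge4J+5$ outside an event of probability at most $4^{-n}$. Assume this inequality, and put
\[
Y=\{g:\theta(q(g))\ge2J+2\},\qquad Y'=\{g:\theta'(q(g))\ge2J+2\}.
\]
Since $\theta(q(wg))\ge\theta(q(w))-\theta'(q(g))-1$, we have
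\begin{equation}\label{ping}
w(\G\setminus Y')\subset Y.
\end{equation}

Fix $f=f_i$ and $f'=f'_j$. Let $\zeta\in M_0$ be such that $\|q(g)\|=O(n)$ on $\supp\zeta$. If $y\in\supp f$ and $yg\in Y$, then $\theta(yq(g))\ge1$, by \eqref{qc} and \eqref{small}. By \eqref{count}, for each $g\in\supp\zeta$ the number of such $y$ is $\lesssim1$. The Cauchy--Schwarz inequality gives
\begin{align*}
\|P_Y(f\zeta)\|_2^2&\le\sum_{h\in Y}\Bigl(\sum_{y\in\supp f}\|f_y\|_\infty\|\zeta_{y^{-1}h}\|_2\Bigr)^2\\
&\le\Bigl(\sum_y\|f_y\|_\infty^2\Bigr)\sum_g\|\zeta_g\|_2^2\,\bigl|\{y\in\supp f:yg\in Y\}\bigr|.
\end{align*}
Using \eqref{coeff}, and arguing in the same way for $f'$, we obtain
\begin{equation}\label{cone}
\|P_Y(f\zeta)\|_2\lesssim\|f\|_2\|\zeta\|_2,\qquad\|P_{Y'}(f'\zeta)\|_2\lesssim\|f'\|_2\|\zeta\|_2.
\end{equation}

Put $x=f^*u_wf'$. The elements $x$, $x^*$, and $xx^*$ are supported on words of length $O(n)$ in a fixed finite set, so \eqref{cone} applies to them. By \eqref{small} for $f'$ and by \eqref{ping}, the element $u_wf'$ is supported in $Y$. Thus $\|x\|_2^2=\ip{u_wf'}{P_Y(fx)}$, and hence
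\begin{equation}\label{two}
\|x\|_2\lesssim\|f\|_2\|f'\|_2.
\end{equation}
Next, $\|x\|_4^4=\|xx^*\|_2^2=\ip{u_wf'x^*}{fxx^*}$. Split $f'x^*$ into its parts on and off $Y'$. By \eqref{ping}, \eqref{cone}, and \eqref{opnorm},
\begin{align*}
\|xx^*\|_2^2&\le\|P_{Y'}(f'x^*)\|_2\,\|fxx^*\|_2+\|f'x^*\|_2\,\|P_Y(fxx^*)\|_2\\
&\lesssim2^{n/2}\bigl(\|f\|_2+\|f'\|_2\bigr)\|x\|_2\,\|xx^*\|_2.
\end{align*}
Together with \eqref{two}, this proves (2).
\end{proof}

The last ingredient does not involve the group. For a finite family $\mathcal P$ of pairwise orthogonal projections in $A$, let $\Pi_{\mathcal P}=\sum_{p\in\mathcal P}p\otimes p$, acting on $L^2(A)\otimes L^2(A)$.

\begin{prop}\label{entropy}
Let $A$ be a regular abelian subalgebra of a ${\rm II}_1$ factor $M$, and suppose that $A$ is not weakly compact. Then for all $\varepsilon,\eta>0$ there is a random pair $(v,\mathcal P)$ with finitely many values, where $v\in\N$ and $\mathcal P$ is a finite family of pairwise orthogonal projections in $A$, such that
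\[
\tau\Bigl(\sum_{p\in\mathcal P}p\Bigr)\ge1-\varepsilon\ \text{ always},\qquad\bigl\|\E\,(\sigma_v\otimes\sigma_v)^*\Pi_{\mathcal P}\bigr\|\le\eta.
\]
\end{prop}

\begin{proof}
Let $\mathcal K$ be the set of restrictions to $A$ of the states on $\mathbb B(L^2(A))$ that are invariant under conjugation by $\mathcal U(A)$ and all the $\sigma_v$. It is weak$^*$ compact and convex, possibly empty, and $\tau\notin\mathcal K$. So there are $c\in(0,1/2)$ and a self-adjoint contraction $y\in A$ with $\tau(y)=0$ and $\varphi(y)\ge2c$ for all $\varphi\in\mathcal K$. Choose $m$ with $(1-c/2)^{m/2}\le\eta$.

Replacing $y$ by a convex combination of its $\N$-conjugates preserves these properties. Since $M$ is a factor, $\N$ acts ergodically on $A$, so we may assume that $\|y\|_2$ is as small as we like. The spectral projection $e=1_{(-\infty,c]}(y)$ then satisfies $\tau(e)\ge1-\varepsilon/m$. As $y\le c+(1-e)$, it also satisfies
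\begin{equation}\label{sep}
\varphi(e)\le1-c\qquad(\varphi\in\mathcal K).
\end{equation}

For a finite symmetric set $F\subset\N$ and a finite partition $\mathcal Q$ of $1$ in $A$, consider the positive contraction
\[
\Delta=\Pi_{\mathcal Q}\Bigl(\frac12+\frac1{2|F|}\sum_{v\in F}\sigma_v\otimes\sigma_v\Bigr)\Pi_{\mathcal Q}.
\]
We claim that $\|(e\otimes1)\Delta^l\|^2\le1-c/2$ for some $F$, $\mathcal Q$, and $l\ge1$. Otherwise, for every choice there is a vector $\xi=\Delta^l\xi_0$ with $\|\xi_0\|=1$ and $\|(e\otimes1)\xi\|^2>1-c/2$. It satisfies $\Pi_{\mathcal Q}\xi=\xi$ and $\|(1-\Delta)\xi\|\le1/l$. Consequently $(a\otimes a^*)\xi=\xi$ for all unitaries $a$ in the span of $\mathcal Q$, and
\[
\|(\sigma_v\otimes\sigma_v)\xi-\xi\|^2\le4|F|/l\qquad(v\in F).
\]
Let $F$ increase, $\mathcal Q$ refine, and $l/|F|\to\infty$. Unitaries with finite spectrum are norm dense in $\mathcal U(A)$. So any cluster point of the states $Z\mapsto\ip{(Z\otimes1)\xi}{\xi}/\|\xi\|^2$ restricts to some $\varphi\in\mathcal K$. It has $\varphi(e)\ge1-c/2$, which contradicts \eqref{sep}.

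For the data given by the claim, $((e\otimes e)\Delta^l)^m$ has norm at most $\eta$. Expand the averages and move the unitaries to the left. This writes the operator as $\E(\sigma_v\otimes\sigma_v)^*\Pi_{\mathcal P}$, where $\sum_{p\in\mathcal P}p$ is always a product of $m$ conjugates of $e$. Such a product has trace at least $1-\varepsilon$.
\end{proof}

\section{Weak Compactness and Cartan Subalgebras}

\subsection{Regular abelian subalgebras are weakly compact}

\begin{proof}[Proof of Theorem \ref{D}]
Suppose that $A$ is not weakly compact. We construct two transfer operators, and then bound one of their matrix coefficients from below and from above.

\medskip
\noindent{\bf Step 1.} {\it The operators.}
The span of $\N$ is a weakly dense $*$-subalgebra of $M$. By Kaplansky's theorem it contains contractions $\hat u_b$, for $b\in\supp\mu$, with $\hat u_{b^{-1}}=\hat u_b^*$ and $\|\hat u_b-u_b\|_2\le1/100$. Fix $\Lambda\ge1$ such that every $\hat u_b/\Lambda$ is a convex combination of elements of $\N$. Let $S$ be the transfer operator of the system consisting of the single pair $(\hat u_b,u_b)$, where $b$ has law $\mu$. Then $S=S^*$ and $\|S1-1\|_2\le1/100$.

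Now put $\eta=2^{-5}\Lambda^{-30}$, and take $(v,\mathcal P)$ from Proposition \ref{entropy} with $\varepsilon=200^{-2}$. Write $\mathcal P=(p_i)_i$ and
\[
R=\E(\sigma_v\otimes\sigma_v)^*\Pi_{\mathcal P},\qquad\|R\|\le\eta.
\]
For each value of $(v,\mathcal P)$, approximate $v$ in $\|\cdot\|_2$ by a contraction $\tilde v\in M_0$. Approximate the $p_i$ by self-adjoint elements $\tilde p_i\in M_0$ with $\sum_i\tilde p_i^2\le1$. To find these, choose for each sign vector $s$ a self-adjoint contraction $y_s\in M_0$ close to $\sum_is_ip_i$, and let $\tilde p_i$ be the average of $s_iy_s$ over all $s$. The required bound is Bessel's inequality.

Let $T$ be the transfer operator of the system $(p_iv,\tilde p_i\tilde v)_i$. If the approximations are good enough, then $\|T1-1\|_2\le1/100$. Put
\[
Q=ST^*TS.
\]
Then $0\le Q\le S^2\le1$, and $\lambda:=\ip{Q1}{1}=\|TS1\|_2^2\ge(0.98)^2$.

\medskip
\noindent{\bf Step 2.} {\it The lower bound.}
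The moments $m_j=\ip{Q^j1}{1}$ form a log-convex sequence, so $m_{j+1}/m_j\ge\lambda$ for all $j$. Apply Jensen's inequality to the spectral measure of $S^2$ at the vector $Q^n1$, and use $S^2\ge Q$. This gives
\begin{equation}\label{lower}
\ip{S^{6n}Q^n1}{Q^n1}\ge m_{2n}\Bigl(\frac{m_{2n+1}}{m_{2n}}\Bigr)^{3n}\ge\lambda^{5n}\ge(0.8)^n.
\end{equation}

\medskip
\noindent{\bf Step 3.} {\it Two consequences of the commutativity of $A$.}
Let $(K_i,L_i)_i$ and $(K'_j,L'_j)_j$ be independent copies of the product system with transfer operator $Q^n$. Independently of these, let $w=b_1\cdots b_{6n}$ be as in Proposition \ref{marker} with $k=2n$. Put
\[
U=\hat u_{b_1}\cdots\hat u_{b_{6n}},\qquad X_{ij}=K_iUK_j'^*.
\]
We claim that
\begin{equation}\label{true}
\sum_{i,j}\|X_{ij}\|_1\le\Lambda^{10n},\qquad\E\sum_i\|K_i\|_2^4\le\Lambda^{8n}\eta^{2n}.
\end{equation}

The word $X_{ij}$ has $10n$ factors of the form $\hat u_b$, and these do not depend on $(i,j)$. Its other factors have the form $pv$ or $v^*p$, where only the projections depend on $(i,j)$. If every $\hat u_b$ is replaced by an element of $\N$, the word becomes $ze_{ij}$, where $z$ is a unitary and the $e_{ij}$ are pairwise orthogonal projections of $A$. Since $\sum_{i,j}\|ze_{ij}\|_1\le1$, the first estimate follows by convexity.

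For the second estimate, write $K_i=\Lambda^{2n}\E'K_i^\circ$. Here $K_i^\circ$ is obtained by replacing the $2n$ factors $\hat u_b$ with independently chosen random elements of $\N$, and $\E'$ averages over these choices. By convexity, $\|K_i\|_2^4\le\Lambda^{8n}\E'\|K_i^\circ\|_2^4$. For $y\in A\otimes A$ we have
\[
\E\sum_{p\in\mathcal P}(pv\otimes pv)^*\,y\,(pv\otimes pv)=Ry.
\]
In the same way the factors $v^*p$ give $R^*$, and the random normalizers give an average $W$ of unitary operators. Therefore
\[
\E\,\E'\sum_i\tau(K_i^{\circ*}K_i^\circ)^2=\ip{(WR^*RW)^n(1\otimes1)}{1\otimes1}\le\eta^{2n}.
\]
This proves \eqref{true}.

\medskip
\noindent{\bf Step 4.} {\it The upper bound.}
Put $a_i=L_i^*$ and $a'_j=L_j'^*$, and let $\Theta=\sum_ia_iK_i$ and $\Theta'=\sum_ja'_jK'_j$. By independence,
\begin{equation}\label{overlap}
\ip{S^{6n}Q^n1}{Q^n1}=\E\,\tau(\Theta'^*u_w^*\Theta U).
\end{equation}
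Let $\mathcal F$ be the finite set consisting of the $u_b$, the $\tilde p_i\tilde v$, and their adjoints. For each value of the two systems, $(a_i)$ and $(a'_j)$ are $\mathcal F$-families of length $4n$. Let $n$ be a large multiple of $J$, and let $f_i,f'_j$ be given by Proposition \ref{free}.

Call $i$ \emph{light} if $\|f_i\|_2^2\le\eta^n$, and \emph{heavy} otherwise. Do the same for $j$, using $f'_j$. There are at most $\eta^{-n}$ heavy indices $i$. By the Cauchy--Schwarz inequality and \eqref{true},
\[
\E\sum_{i\text{ heavy}}\|K_i\|_2^2\le\Bigl(\eta^{-n}\,\E\sum_i\|K_i\|_2^4\Bigr)^{1/2}\le(\Lambda^8\eta)^{n/2}\le2^{-n}.
\]
Put $\Theta_0=\sum_{i\text{ light}}f_iK_i$, and define $\Theta'_0$ similarly. The column $(K_i)$ and the row $(a_i)$ are contractions. Hence $\|\Theta\|_2\le1$, $\|\Theta_0\|_2\le1$, and
\[
\|\Theta-\Theta_0\|_2\le\Bigl(\sum_i\|a_i-f_i\|_2^2\Bigr)^{1/2}+\Bigl(\sum_{i\text{ heavy}}\|K_i\|_2^2\Bigr)^{1/2}.
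\]
The same holds for the primed elements. By Proposition \ref{free}(1), replacing $\Theta,\Theta'$ with $\Theta_0,\Theta'_0$ in \eqref{overlap} causes an error $\lesssim2^{-n/2}$.

Let $x_{ij}=f_i^*u_wf'_j$. Then
\[
\tau(\Theta_0'^*u_w^*\Theta_0U)=\sum_{i,j\text{ light}}\tau(x_{ij}^*X_{ij}).
\]
This number always has modulus at most one, so the exceptional event of Proposition \ref{free}(2) contributes at most $4^{-n}$ to its expectation. Outside that event,
\[
\sum_{i,j\text{ light}}\|x_{ij}\|_4^4\lesssim(2\eta)^n.
\]
Since $X_{ij}$ is a contraction, $\|X_{ij}\|_{4/3}^{4/3}\le\|X_{ij}\|_1$. H\"older's inequality and \eqref{true} now give
\[
\sum_{i,j\text{ light}}|\tau(x_{ij}^*X_{ij})|\lesssim(2\eta)^{n/4}\Lambda^{30n/4}=2^{-n}.
\]
Altogether, $\ip{S^{6n}Q^n1}{Q^n1}\lesssim2^{-n/2}$. As $2^{-1/2}<0.8$, this contradicts \eqref{lower} for large $n$.
\end{proof}

\subsection{Absence and uniqueness of Cartan subalgebras}
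It remains to locate the weakly compact subalgebras. The first half of the next proof follows Boutonnet, Ioana, and Peterson \cite{BIP}. The second half verifies the form of proper proximality that we need; compare \cite{Ding,OTY}.

\begin{prop}\label{locate}
If $\G$ satisfies condition $\QC$ and $A\subset M=B\rtimes\G$ is regular, abelian, and weakly compact, then $A\prec_MB$.
\end{prop}

\begin{proof}
Let $\varphi$ be a state witnessing weak compactness, and put $\omega(Z)=\varphi(e_AZe_A)$ for $Z\in\mathbb B(L^2(M))$. This state is $A$-central, and it is normal on $M$ and on its commutant $M'$. For $v\in\N$ it is invariant under conjugation by $vv'$, where $v'\in M'$ is right multiplication by $v^*$.

Suppose that $A\not\prec_MB$, so that $\omega$ vanishes on $Me_BM$. Let $\ell^\infty(\G)=C(\beta\G)$ act on $L^2(M)$ by multiplying Fourier coefficients. Since $P_{\{g\}}=u_ge_Bu_g^*$, the restriction of $\omega$ to $\ell^\infty(\G)$ is a Radon probability measure $m$ on $\Omega=\beta\G\setminus\G$.

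\medskip
\noindent{\bf Claim.} If $f$ is a bounded, right $\G$-invariant Borel function on $\Omega$, then all left translates of $f$ have the same integral against $m$.

\medskip
Let $(\pi,\mathcal H,\xi)$ be the GNS representation of $\omega$. Extend $f$ by zero to $\beta\G$, and define $\pi(f)\in\pi(\ell^\infty(\G))''$ by the spectral theorem. Let $p_0$ be the projection onto the closed span of $\pi(M)\pi(M')\xi$. Both $M$ and $M'$ act normally on this subspace. The operator $F=p_0\pi(f)p_0$ commutes with the right actions of $B$ and $\G$, and therefore with $\pi(M')$.

For $v\in\N$, the formula $U_v\pi(Z)\xi=\pi(Zvv')\xi$ defines a unitary that commutes with the range of $\pi$ and with $p_0$. For $x\in M$, the operator $F\pi(x)$ thus commutes with both $U_v$ and $\pi(v')$. Since $U_v\xi=\pi(v')\pi(v)\xi$, we get
\[
\ip{F\pi(x)\pi(v)\xi}{\pi(v)\xi}=\ip{F\pi(x)\xi}{\xi}.
\]
Replacing $x$ by $xv^*$ shows that $\ip{\pi(y)F\pi(x)\xi}{\xi}=\ip{F\pi(xy)\xi}{\xi}$ for $y=v^*$. By regularity and normality this holds for all $y\in M$. Taking $y=u_s$ and $x=u_s^*$ proves the claim. $\blacksquare$

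\medskip
Let $\Omega_\infty$ be the closed set of $z\in\Omega$ with $\lim_{g\to z}\|q(g)\|=\infty$. It is invariant on both sides. For $f\in\ell^\infty(\G)$ put
\[
\hat f(g)=\|q(g)\|^{-p}\sum_xf(x)\,|q(g)|(x)^p,
\]
with $\hat f(g)=0$ if $q(g)=0$, and extend $\hat f$ continuously to $\beta\G$. For fixed $s,t\in\G$, the difference $q(sgt)-sq(g)$ is bounded in $g$. So on $\Omega_\infty$ the function $\hat f$ is right invariant, and $f\mapsto\hat f$ commutes with left translations. By the claim, $f\mapsto\int_{\Omega_\infty}\hat f\,dm$ is a left invariant positive functional on $\ell^\infty(\G)$. Since $\G$ is non-amenable, $m(\Omega_\infty)=0$.

For $z\in\Omega\setminus\Omega_\infty$, the weak limit $\bar q(z)=\lim_{g\to z}q(g)$ exists in the reflexive space $V$. Its coordinates, and hence its norm, are Borel functions of $z$. As $gq(t)\to0$ weakly when $g\to z$, \eqref{qc} gives
\[
\|\bar q(zt)-\bar q(z)\|\le1,\qquad\|\bar q(sz)-q(s)-s\bar q(z)\|\le1.
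\]
Thus $r(z)=\sup_t\|\bar q(zt)\|$ is a finite, right invariant Borel function. Choose $r_0$ with $m(\{r\le r_0\})>1/2$. By the claim, for every $s\in\G$ there is a point $z$ with $r(z)\le r_0$ and $r(sz)\le r_0$. It follows that $\|q(s)\|\le2r_0+1$ for all $s$, contrary to the unboundedness of $q$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{A} and \ref{B}]
In both cases $M$ is a ${\rm II}_1$ factor, with $B=\mathbb C$ in the first and $B=L^\infty(X)$ in the second. By Theorem \ref{D} and Proposition \ref{locate}, every regular abelian subalgebra $A\subset M$ satisfies $A\prec_MB$. If $B=\mathbb C$, this means that $A$ has an atom, which proves Theorem \ref{A}. If $A$ and $B$ are Cartan subalgebras, it implies that they are unitarily conjugate, which proves Theorem \ref{B}.
\end{proof}

\subsection{Further consequences}

\begin{cor}
Let $\G\ca X$ be as in Theorem \ref{B}. If a free, ergodic p.m.p.\ action $\G'\ca X'$ of any countable group has an isomorphic crossed product, then the two actions are orbit equivalent. If moreover $\G$ has property {\rm(T)} and $\G\ca X$ is profinite, then they are virtually conjugate.
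\end{cor}

\begin{proof}
By Theorem \ref{B}, the isomorphism can be chosen to carry $L^\infty(X')$ onto $L^\infty(X)$. Singer's theorem \cite{Si} then gives an orbit equivalence. The last assertion follows from Ioana's orbit equivalence superrigidity theorem for profinite actions of property (T) groups \cite{IoProf}.
\end{proof}

\subsection{Remark on arbitrary actions}
We have not proved uniqueness of the Cartan subalgebra for all free, ergodic p.m.p.\ actions. For acylindrically hyperbolic groups that statement is Conjecture B of \cite{ChStr}. Compactness enters our proof only through \eqref{coeff}, but some hypothesis on the action is necessary in Theorem \ref{D}: for a Bernoulli action of a non-amenable group, $L^\infty(X)$ itself is not weakly compact. The general case would require a version of Proposition \ref{entropy} relative to $L^\infty(X)$. The $\ell^p$ coefficients are also used in an essential way, in \eqref{count}, so we do not cover all the mixing representations allowed in \cite{CSU}.

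\begin{question}
Does Theorem \ref{B} hold for every free, ergodic p.m.p.\ action of a group satisfying $\QC$? Does Theorem \ref{A} hold for unbounded quasi-cocycles into arbitrary mixing, non-amenable orthogonal representations?
\end{question}

\begin{thebibliography}{99}

\bibitem{BIP} R. Boutonnet, A. Ioana, and J. Peterson, {\it Properly proximal groups and their von Neumann algebras}, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 54} (2021), 445--482.

\bibitem{ChPrime} I. Chifan, {\it Primeness for von Neumann algebras arising from negatively curved groups}, preprint (2026). arXiv:2612.21612

\bibitem{ChStr} I. Chifan, {\it Structural results for von Neumann algebras arising from some classes of acylindrically hyperbolic groups}, preprint (2026). arXiv:2612.25591

\bibitem{CIK} I. Chifan, A. Ioana, and Y. Kida, {\it $W^*$-superrigidity for arbitrary actions of central quotients of braid groups}, Math. Ann. {\bf 361} (2015), 563--582.

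\bibitem{CS} I. Chifan and T. Sinclair, {\it On the structural theory of ${\rm II}_1$ factors of negatively curved groups}, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 46} (2013), 1--33.

\bibitem{CSU} I. Chifan, T. Sinclair, and B. Udrea, {\it Inner amenability for groups and central sequences in factors}, Ergodic Theory Dynam. Systems {\bf 36} (2016). arXiv:1307.5002

\bibitem{DI} Y. Dabrowski and A. Ioana, {\it Unbounded derivations, free dilations and indecomposability results for ${\rm II}_1$ factors}. arXiv:1212.6425

\bibitem{Ding} C. Ding, {\it First $\ell^2$-Betti numbers and proper proximality}. arXiv:2211.05951

\bibitem{HS} I. Holopainen and P. M. Soardi, {\it $p$-harmonic functions on graphs and manifolds}, Manuscripta Math. {\bf 94} (1997), 95--110.

\bibitem{HO} M. Hull and D. Osin, {\it Induced quasi-cocycles on groups with hyperbolically embedded subgroups}, Algebr. Geom. Topol. {\bf 13} (2013), 2635--2665.

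\bibitem{IoProf} A. Ioana, {\it Cocycle superrigidity for profinite actions of property (T) groups}, Duke Math. J. {\bf 157} (2011), 337--367.

\bibitem{IoAFP} A. Ioana, {\it Cartan subalgebras of amalgamated free product ${\rm II}_1$ factors}, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 48} (2015), 71--130.

\bibitem{IoICM} A. Ioana, {\it Rigidity for von Neumann algebras}, Proceedings of the International Congress of Mathematicians, 2018. arXiv:1712.00151

\bibitem{Osin} D. Osin, {\it Acylindrically hyperbolic groups}, Trans. Amer. Math. Soc. {\bf 368} (2016), 851--888.

\bibitem{OTY} D. Osin, K. Toyosawa, and Z. Yang, {\it A paradoxical route from hyperbolic geometry to proper proximality}, preprint (2026). arXiv:2609.21896

\bibitem{OPI} N. Ozawa and S. Popa, {\it On a class of ${\rm II}_1$ factors with at most one Cartan subalgebra}, Ann. of Math. {\bf 172} (2010), 713--749.

\bibitem{OPII} N. Ozawa and S. Popa, {\it On a class of ${\rm II}_1$ factors with at most one Cartan subalgebra, II}, Amer. J. Math. {\bf 132} (2010), 841--866.

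\bibitem{PeTho} J. Peterson and A. Thom, {\it Group cocycles and the ring of affiliated operators}, Invent. Math. {\bf 185} (2011), 561--592.

\bibitem{Po} S. Popa, {\it On a class of type ${\rm II}_1$ factors with Betti numbers invariants}, Ann. of Math. {\bf 163} (2006), 809--899.

\bibitem{PVI} S. Popa and S. Vaes, {\it Unique Cartan decomposition for ${\rm II}_1$ factors arising from arbitrary actions of free groups}, Acta Math. {\bf 212} (2014), 141--198.

\bibitem{PVII} S. Popa and S. Vaes, {\it Unique Cartan decomposition for ${\rm II}_1$ factors arising from arbitrary actions of hyperbolic groups}, J. Reine Angew. Math. {\bf 694} (2014), 215--239.

\bibitem{Si} I. M. Singer, {\it Automorphisms of finite factors}, Amer. J. Math. {\bf 77} (1955), 117--133.

\bibitem{Tho} A. Thom, {\it Low degree bounded cohomology and $L^2$-invariants for negatively curved groups}, Groups Geom. Dyn. {\bf 3} (2009), 343--358.

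\bibitem{Vo} D. Voiculescu, {\it The analogues of entropy and of Fisher's information measure in free probability theory III: The absence of Cartan subalgebras}, Geom. Funct. Anal. {\bf 6} (1996), 172--199.

\end{thebibliography}

\end{document}
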